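\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\def\wt{\widetilde}
\def\wh{\widehat}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\cpb{\overline{\mathbb{CP}^2}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\newtheorem{main}{Theorem}
\newtheorem{propo}[main]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Yamabe invariant of 4-manifolds mapping to a hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $4$-manifold with a map to a hyperbolic surface, we prove a sharp bound on the Yamabe invariant in terms of the minimal genus of the fiber class. It follows that a symplectic $4$-manifold can attain LeBrun's bound only if it satisfies Arakelov's inequality. We exhibit symplectic manifolds of general type which miss that bound by a definite factor, for a reason that neither Seiberg--Witten basic classes nor simplicial volume detect.
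\end{abstract}

\maketitle

\section{Introduction}

The Yamabe invariant $Y(M)$ of a closed $4$-manifold is the supremum, over all conformal classes, of the scalar curvature of a Yamabe minimizer of unit volume. It depends on the smooth structure, and most of what is known about this dependence comes from Seiberg--Witten theory. If $M$ is a symplectic manifold of general type with minimal model $X$, LeBrun \cite{L1,L2} proved that
\begin{equation}\label{LB}
Y(M)\leq -4\pi\sqrt{2c_1^2(X)},
\end{equation}
with equality for complex surfaces. He asked when equality holds. \c Suvaina \cite{Su} showed that it holds for many rational blowdowns which carry no complex structure, but did not expect it to hold in general.

There is one simple way for equality to fail. A Kodaira fibration with the reversed orientation is still symplectic and has the same Yamabe invariant, while its $c_1^2$ is smaller (compare \cite{Ko}). This is only LeBrun's theorem applied in the other orientation, and the argument does not survive a blow-up. The only other upper bound we know for symplectic manifolds is the one by simplicial volume, recently announced in \cite{OA}; see also \cite{MZZ}. We prove a bound of a different kind, which can be stronger than both.

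Let $f:M\to B$ be a smooth map to a closed oriented surface of genus $h\geq2$. Let $\wt M\to M$ be the pull-back of the universal covering $\HH^2\to B$. The lift $\wt f:\wt M\to\HH^2$ is proper, so its regular fibers define a class $F\in H_2(\wt M;\ZZ)$. For a closed oriented surface $S$ with components $S_i$, put $\chi_-(S)=\sum_i\max\{0,-\chi(S_i)\}$. We define
$$x(f)=\min\{\chi_-(S)\mid S\subset \wt M \text{ smoothly embedded},\ [S]=F\}.$$
We write $s$ for the scalar curvature and $s_-=\max\{0,-s\}$.

\begin{main}\label{main}
Let $M$ be a closed, connected, oriented $4$-manifold, and let $f:M\to B$ be a map to a closed oriented surface of genus at least two. Then every Riemannian metric on $M$ satisfies
\begin{equation}\label{mainineq}
\int_M s_-^2\,d\mu\ \geq\ 64\pi^2\,|\chi(B)|\,x(f).
\end{equation}
In particular, if $x(f)>0$ then $Y(M)\leq-8\pi\sqrt{|\chi(B)|\,x(f)}$.
\end{main}

\begin{rmk}
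Equality holds in \eqref{mainineq} for the product of two hyperbolic surfaces. The proof uses no gauge theory and no spin hypothesis, and the fibers may be null-homotopic on the level of fundamental groups. Any lower bound for the genus of smooth surfaces in the class $F$ thus becomes a bound for the Yamabe invariant.
\end{rmk}

The adjunction inequality is one such lower bound, and it gives a necessary condition for equality in \eqref{LB}.

\begin{main}\label{main2}
Let $M$ be a closed symplectic $4$-manifold with $b^+\geq2$ and minimal model $X$. For every map $f:M\to B$ as above,
$$Y(M)\leq-8\pi\sqrt{|c_1(M)\cdot f^*c_1(B)|}.$$
Hence equality in \eqref{LB} requires $c_1^2(X)\geq2|c_1(M)\cdot f^*c_1(B)|$. For a Lefschetz fibration with fiber genus $g\geq 2$ and base genus $h\geq 2$, this is Arakelov's inequality
\begin{equation}\label{Ar}
c_1^2(X)\geq 8(g-1)(h-1).
\end{equation}
\end{main}

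For holomorphic fibrations \eqref{Ar} is classical \cite{Ar}. Symplectic fibrations can violate it, and we obtain the following examples.

\begin{main}\label{main3}
Let $1<\lambda<3/2$. For all sufficiently large $h$ there is a minimal symplectic $4$-manifold $M$ of general type, whose fundamental group is the surface group of genus $h$, such that for every $l\geq0$
$$Y(M\#l\cpb)\leq-4\pi\sqrt{2\lambda\, c_1^2(M)}.$$
These manifolds have zero simplicial volume. The Seiberg--Witten basic classes of their finite covers, taken with either orientation, give no bound better than \eqref{LB}.
\end{main}

The last sentence is made precise in Proposition \ref{undetected}. We do not determine the exact Yamabe invariants of these examples. Our method needs an infinite fundamental group, so it leaves open whether \eqref{LB} is always sharp for simply connected manifolds. It also does not settle whether $Y=0$ in Kodaira dimensions $0$ and $1$.

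\medskip

Theorem \ref{main} rests on an inequality of Gauss--Bonnet type for manifolds with boundary. We write $H$ for the mean curvature with respect to the outward normal $n$, so that $H>0$ for a Euclidean ball.

\begin{propo}\label{GB}
Let $\Omega$ be a compact oriented Riemannian $4$-manifold with boundary. Let $\Lambda>2\pi$, and let $\vartheta:\partial\Omega\to\RR/\Lambda\ZZ$ be a smooth map with $H>|\nabla\vartheta|$. Suppose that every closed surface embedded in the interior of $\Omega$ and homologous to a regular fiber of $\vartheta$ has $\chi_-\geq x$. Then
$$\int_\Omega s_-^2\,d\mu\geq32\pi(\Lambda-2\pi)\,x.$$
\end{propo}

The model is a surface times a convex disk whose boundary has total curvature $\Lambda$. In Sect.~\ref{cut} we cut a finite cover of $M$ along minimal hypersurfaces to obtain a domain of this kind. In Sect.~\ref{est} we sweep the domain by a two-parameter family of surfaces, and prove Proposition \ref{GB} and Theorems \ref{main} and \ref{main2}. The examples are in Sect.~\ref{examples}.

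\medskip

Several ingredients come from earlier work. The descent to surfaces is that of Schoen and Yau \cite{SY}, with the capillary hypersurfaces and $\mu$-bubbles used by Gromov \cite{Gr} and Li \cite{Li}. Reading off volume from a monotone family of minimizers goes back to Bavard and Pansu \cite{BP} and Bray \cite{Br}. Cutting along minimal surfaces to estimate volume appears in \cite{AST}, and the exchange argument of Sect.~\ref{second} is in the manner of \cite{FHS}. In dimension three, scalar curvature was related to minimal genus by Kronheimer and Mrowka \cite{KM} and by Stern \cite{St}. Their estimates involve a harmonic norm which depends on the metric, whereas the right-hand side of \eqref{mainineq} does not.

\section{Cutting along minimal hypersurfaces}\label{cut}

The goal of this section is the following construction.

\begin{prop}\label{polygon}
Let $f:M\to B$ be as in Theorem \ref{main}, with $x(f)>0$. Fix a metric on $M$ and $\eps>0$. There are an integer $d\geq1$, a compact Riemannian $4$-manifold $\Omega$ whose interior embeds smoothly in $\wt M$, and a smooth map $\vartheta:\partial\Omega\to\RR/\Lambda\ZZ$, such that:
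\begin{itemize}
\item[(1)] $H>|\nabla\vartheta|$, and the fibers of $\vartheta$ represent $\pm F$ in $\wt M$;
\item[(2)] $\Lambda-2\pi\geq2\pi d|\chi(B)|-\eps$;
\item[(3)] $\int_\Omega s_-^2\,d\mu\leq d\int_Ms_-^2\,d\mu+\eps$.
\end{itemize}
\end{prop}

We denote by $\Per(E)$ the perimeter of a set in the interior of the ambient manifold. We use four standard facts.

\smallskip
(a) In dimension at most four, a set which locally minimizes perimeter has smooth boundary. The same holds with a smooth positive weight and a volume term. A free boundary is smooth and meets the boundary of the manifold orthogonally \cite{Gru}. In a covering of a compact manifold, a minimizing boundary of finite area is compact, by the monotonicity formula.

(b) Consider a covering of a compact connected manifold, possibly with boundary, such that the action of the fundamental group on the fiber has no invariant mean. Then $\Vol(A)\leq C\Per(A)$ for all subsets $A$ of finite volume. This is the usual comparison with the F\o lner condition; see \cite{Bro}. It applies when the action factors through a non-amenable group with trivial or cyclic stabilizers.

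(c) Let $O$ be a domain carrying a vector field $Z$ with $|Z|\leq1$ and $\dv Z<0$, equal to the outward normal along the frontier of $O$. If $0<\Vol(O\setminus E)<\infty$, the divergence theorem on $O\setminus E$ gives
\begin{equation}\label{barrier}
\Per(E\cup O)<\Per(E)-\int_{T}\langle Z,n\rangle,
\end{equation}
where $T$ is the trace of $O\setminus E$ on the boundary of the manifold.

(d) Every compact subset of a covering of $B$ with cyclic fundamental group embeds in an intermediate finite covering of $B$ \cite{Sc}.

\subsection{The first cut}
If $f_*\pi_1(M)$ had infinite index in $\pi_1(B)$, no component of $\wt M$ would map onto $\HH^2$, and $F$ would vanish. So the index is finite.

Give $B$ a hyperbolic metric, and choose a non-separating simple closed geodesic $\gamma$. After a homotopy, $f$ is transverse to $\gamma$. The annulus $\wh B=\HH^2/\langle\gamma\rangle$ is divided by $\gamma$ into two halves. Let $E^0$ be the preimage of one half in $\wh M=\wt M/\langle\gamma\rangle$. We minimize $\Per(E)$ among the sets with $\Vol(E\triangle E^0)<\infty$. By (b),
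$$\Vol(E\triangle E^0)\leq C(\Per(E)+\Per(E^0)),$$
so a minimizer $E$ exists. By (a), $\partial E$ is a compact minimal hypersurface, and therefore $E\triangle E^0$ is bounded.

Choose a compact annulus $A\subset\wh B$ around $\gamma$ whose interior contains the images of $\partial E$ and $E\triangle E^0$. By (d), $A$ embeds in a finite covering $B'$ of $B$, of some degree $d$. Then $\partial E$ embeds in the induced covering $M'$ of $M$. Cut $M'$ along $\partial E$ to obtain a compact manifold $W$, and cut $B'$ along $\gamma$ to obtain a connected surface $R$ with $\chi(R)=d\chi(B)$.

Compose $M'\to B'$ with a map homotopic to the identity which collapses $A$ onto $\gamma$. Over $A$, send the points of $E$ to the copy of $\gamma$ on the side of $E^0$, and the other points to the other copy. This defines
$$\varphi:(W,\partial W)\to(R,\partial R).$$
After a homotopy, $\varphi$ is smooth and $\varphi^{-1}(\partial R)=\partial W$. Let $\wt\varphi:\wt W\to\wt R$ be its pull-back to the universal covering of $R$. The interior of $\wt W$ embeds in $\wt M$, and the fibers of $\wt\varphi$ represent $F$.

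We discard the components of $W$ whose fundamental groups have image of infinite index in $\pi_1(R)$. As above, they contribute nothing to the fiber class. Now (b) holds on $\wt W$. Finally, $\partial W$ is minimal, so a conformal change which is arbitrarily small in $C^2$ makes it strictly mean convex. We choose this change so that
\begin{equation}\label{W}
\int_Ws_-^2\,d\mu\leq d\int_Ms_-^2\,d\mu+\eps/2 .
\end{equation}

\subsection{The second cut}\label{second}
Put $k=1-\chi(R)\geq3$. Cut $R$ into a disk along $k$ disjoint geodesic arcs orthogonal to $\partial R$, and make $\varphi$ transverse to them. The disk lifts to a convex right-angled $4k$-gon $P\subset\wt R$. Its sides are arcs $a_i$, $i\in\ZZ/2k\ZZ$, alternating with segments of distinct boundary lines $\ell_i$ of $\wt R$. The arc $a_i$ joins $\ell_{i-1}$ to $\ell_i$. Let $D_i$ be the closed side of $a_i$ away from $P$. The $D_i$ are pairwise disjoint. The group $\pi_1(R)$ is freely generated by side pairings $\gamma_i=\gamma_{i'}^{-1}$, where $\gamma_i$ maps $a_i$ to $a_{i'}$ and the complement of $D_i$ to the interior of $D_{i'}$.

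We call the part of $\partial\wt W$ over a boundary line a \emph{wall}. Put $E_i^0=\wt\varphi^{-1}(D_i)$. Choose $r>0$ so small that the following hold. The hypersurfaces at distance at most $2r$ from $\partial W$ are embedded and strictly mean convex. The $2r$-collar of each wall, other than those over $\ell_{i-1}$ and $\ell_i$, is either contained in $E_i^0$ or disjoint from it.

Call $E$ \emph{$i$-admissible} if $\Vol(E\triangle E_i^0)<\infty$ and $E$ agrees with $E_i^0$ on the $r$-collars of these other walls. By (b), there are $i$-admissible sets of least perimeter. They agree with $E_i^0$ on the $2r$-collars as well. This follows by applying \eqref{barrier} to the set or to its complement, with $Z$ the gradient of the distance to the wall. So by (a) their boundaries are compact minimal hypersurfaces, which meet only the walls over $\ell_{i-1}$ and $\ell_i$, and meet them orthogonally. They differ from $E_i^0$ by bounded sets.

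Let $\rho_i$ be the signed distance to $a_i$, negative in $D_i$, composed with $\wt\varphi$. Among the minimizers choose $E_i$ which minimizes
$$J_i(E)=\int(1_E-1_{E_i^0})\rho_i=\int_{E\triangle E_i^0}|\rho_i|.$$
It exists by compactness and Fatou's lemma. The map $E\mapsto\wt W\setminus\gamma_iE$ identifies the problems for $i$ and $i'$. We may therefore arrange that
\begin{equation}\label{pair}
E_{i'}=\wt W\setminus\gamma_iE_i .
\end{equation}

\begin{lem}\label{disjoint}
For $i\neq j$, the set $E_i\cap E_j$ has measure zero.
\end{lem}

\begin{proof}
A boundary line contained in $D_i$ is disjoint from $D_j$. Hence $E_i\setminus E_j$ is $i$-admissible, and likewise $E_j\setminus E_i$ is $j$-admissible. Since
$$\Per(E_i\setminus E_j)+\Per(E_j\setminus E_i)\leq\Per(E_i)+\Per(E_j),$$
both are minimizers. Passing to them lowers $J_i+J_j$ by $\int_{E_i\cap E_j}(\rho_i+\rho_j)$. But $\rho_i+\rho_j>0$ everywhere, because a path from $D_i$ to $a_j$ must first cross $a_i$, and similarly with $i$ and $j$ exchanged.
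\end{proof}

Let $\Omega_0$ be the closure of $\wt W\setminus\bigcup_i\overline{E_i}$. It is compact. By \eqref{pair} and Lemma \ref{disjoint}, a nontrivial reduced word in the $\gamma_i$ maps $\Omega_0$ into some $\overline{E_j}$. So the translates of $\Omega_0$ have disjoint interiors, and
\begin{equation}\label{Om}
\int_{\Omega_0}s_-^2\,d\mu\leq\int_Ws_-^2\,d\mu .
\end{equation}

By the interior and boundary maximum principles, a component of $\partial E_i$ and a component of $\partial E_j$ are either disjoint or equal. Shared components do not meet $\Omega_0$. Every wall other than those over the $\ell_i$ lies in some $E_j$. Thus $\Omega_0$ is a manifold with corners, with $4k$ cyclically ordered and possibly disconnected faces. These are the unshared part of each $\partial E_i$ and the part of $\Omega_0$ in the wall over each $\ell_i$. Only consecutive faces meet, and they meet at right angles.

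Each corner represents $\pm F$. Indeed, the intersection of $\partial E_i$ with the wall over $\ell_i$ is homologous to that of $\partial E_i^0$, which is a fiber of $\wt\varphi$. Two distinct arcs $a_i,a_j$ end on at most one common line. So a shared component has its entire boundary in a single wall, and omitting it does not change the class of the corner in $\wt W$.

Another $C^2$-small conformal change makes the minimal faces strictly mean convex. It preserves the angles and the strict mean convexity of the walls. We choose it to increase $\int_{\Omega_0}s_-^2$ by at most $\eps/2$.

\subsection{Rounding the corners}
\begin{proof}[Proof of Proposition \ref{polygon}]
Number the faces by $j\in\ZZ/4k\ZZ$, and fix $\lambda<1$. Choose a smooth convex curve $\beta$ in the quadrant $y_1,y_2\geq0$ which agrees with the axes outside a compact arc, and has curvature $\kappa>0$ in the interior of that arc. Write its inward normal as $(\cos\alpha,\sin\alpha)$, with $0\leq\alpha\leq\pi/2$.

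Near the corner between faces $j$ and $j+1$, let $y_1,y_2$ be the distances to smooth extensions of these faces. Replace the boundary there by the hypersurface $(y_1,y_2)\in t\beta$, for small $t>0$. Where the boundary has been changed, $\langle\nabla y_1,\nabla y_2\rangle=O(t)$, and therefore
$$|\nabla\alpha|=(1+O(t))\frac\kappa t,\qquad H=(1+O(t))\frac\kappa t+H'.$$
Here $H'$ is the contribution of $\cos\alpha\,\nabla^2y_1+\sin\alpha\,\nabla^2y_2$. It is bounded independently of $t$. When $t$ is small and $\alpha$ is near $0$ or $\pi/2$, it is close to the mean curvature of a face, hence positive. For the remaining values of $\alpha$, the curvature $\kappa$ is bounded away from zero. So $H>\lambda|\nabla\alpha|$ for small $t$.

Let $\Omega\subset\Omega_0$ be the rounded domain. Put $\vartheta=\lambda(j\pi/2+\alpha)$ near this corner, and $\vartheta=\lambda j\pi/2$ on the rest of face $j$. This is a smooth map to $\RR/\Lambda\ZZ$ with $\Lambda=2\pi k\lambda$. Its fiber over $\lambda\pi/4$ is isotopic to a corner, which proves (1). Since $k=1+d|\chi(B)|$, we have (2) for $\lambda$ close to $1$. Finally, (3) follows from \eqref{W} and \eqref{Om}.
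\end{proof}

\section{The Yamabe invariant and scalar curvature estimates}\label{est}

Let $\Omega,\vartheta,\Lambda$ and $x$ be as in Proposition \ref{GB}. We may assume $x>0$. Fix $0<\eps<1/2$, and put $w=s_-+4\eps$.

\subsection{A family of capillary hypersurfaces}
Represent $\vartheta$ in $[-\Lambda/2,\Lambda/2]$. For $a$ in the interval
$$I=\Big(\frac\pi2,\frac{\Lambda-\pi}2\Big),\qquad |I|=\frac{\Lambda-2\pi}2,$$
let $\theta_a$ be the function $\pi/2+|\vartheta|-a$ on $\partial\Omega$, truncated to take values in $[0,\pi]$. For $E\subset\Omega$ set
$$\mathcal A_a(E)=\Per(E)-\int_{E\cap\partial\Omega}\cos\theta_a ,$$
where $E\cap\partial\Omega$ is the trace. Choose a Lipschitz vector field $V$ with $|V|\leq1$ and $\langle V,n\rangle=\cos\theta_a$. If $\nu$ is the outward normal of $E$, then
$$\mathcal A_a(E)=\int_{\partial E\setminus\partial\Omega}(1+\langle V,\nu\rangle)-\int_E\dv V.$$
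So $\mathcal A_a$ is lower semicontinuous, and minimizers exist. For $a\leq a'$ we have $\cos\theta_a\leq\cos\theta_{a'}$, and hence
$$\mathcal A_a(E\cap E')+\mathcal A_{a'}(E\cup E')\leq\mathcal A_a(E)+\mathcal A_{a'}(E').$$
It follows that there is a largest minimizer $E_a$, and that $E_a\subset E_{a'}$. Let $N_a$ be the closure of $\partial E_a\setminus\partial\Omega$.

We call $a$ \emph{regular} if the four numbers $\pm a\pm\pi/2$ are regular values of $\vartheta$. By Sard's theorem almost every $a$ is regular. We need the following regularity theorem.

\begin{thm}[\cite{DM,CEL}]\label{capreg}
In a $4$-manifold, let $E$ minimize $\Per(E)-\int_{E\cap\partial\Omega}\cos\theta$. Near any boundary point where $\theta$ is smooth and $0<\theta<\pi$, the frontier of $E$ is a smooth minimal hypersurface with boundary. It meets $\partial\Omega$ at the angle $\theta$, measured inside $E$.
\end{thm}

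\begin{lem}\label{smooth}
If $a$ is regular, then $N_a$ is a smooth compact minimal hypersurface. Its boundary lies in $\{0<\theta_a<\pi\}$. The parts $\partial_+N_a$ and $\partial_-N_a$ of the boundary, where $\vartheta>0$ and $\vartheta<0$, are each homologous up to sign to a fiber of $\vartheta$.
\end{lem}

\begin{proof}
We show that $E_a$ contains a neighborhood of $\{\theta_a=0\}$. Since $a$ is regular, there is a smooth function $b$ on $\partial\Omega$ with $\{b\geq0\}=\{\theta_a=0\}$, for which $0$ is a regular value. Extend $b$ to a collar, constant along the normals, and let $y$ be the distance to $\partial\Omega$. For small $t>0$ put $\psi=y-tb$ and $Z=\nabla\psi/|\nabla\psi|$. As $H>0$, we have $\dv Z<0$ in a collar of fixed width.

For small $\delta>0$, let $O=\{\psi<\delta\}$. On $O\cap\partial\Omega=\{b>-\delta/t\}$ we have
$$-\langle Z,n\rangle=(1+t^2|\nabla b|^2)^{-1/2}\leq\cos\theta_a .$$
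Indeed, $\cos\theta_a=1$ where $b\geq0$, and $\nabla b\neq0$ where $b=0$. By \eqref{barrier}, $\mathcal A_a(E_a\cup O)<\mathcal A_a(E_a)$ unless $O\subset E_a$.

The same argument for the complement shows that $E_a$ misses a neighborhood of $\{\theta_a=\pi\}$. Smoothness now follows from Theorem \ref{capreg}. The part of $E_a\cap\partial\Omega$ where $\vartheta\geq a-\pi/2$ is a homology between a fiber of $\vartheta$ and $\partial_+N_a$. The case of $\partial_-N_a$ is the same.
\end{proof}

Fix a regular $a$, and let $N$ be the union of the components of $N_a$ with nonempty boundary. It is nonempty because $x>0$. Let $A$ be its second fundamental form and $\eta$ its outward conormal. Let $k$ be the mean curvature of $\partial N$ in $N$.

\begin{lem}\label{first}
There is a smooth function $u>0$ on $N$ with
\begin{equation}\label{u}
\Delta_Nu+(|A|^2+\Ric(\nu,\nu))u=\eps u\ \text{ on }N,\qquad \partial_\eta u+ku\geq1-\eps\ \text{ on }\partial N,
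\end{equation}
such that, for regular $a'$,
\begin{equation}\label{speed}
\liminf_{a'\downarrow a}\frac1{a'-a}\int_{E_{a'}\setminus E_a}w^2\ \geq\ \int_Nw^2u .
\end{equation}
\end{lem}

\begin{proof}
Write $\theta=\theta_a$. Let $\bar\nu$ be the outward conormal of $E_a\cap\partial\Omega$ in $\partial\Omega$, and let $h_\partial$ be the second fundamental form of $\partial\Omega$. Along $\partial N$,
$$n=-\cos\theta\,\nu+\sin\theta\,\eta,\qquad\bar\nu=\sin\theta\,\nu+\cos\theta\,\eta .$$
Move $N$ by the flow of a vector field tangent to $\partial\Omega$, with normal component $u$ along $N$. The mean curvature $H_N$ and the contact angle $\alpha$ vary according to
\begin{equation}\label{var}
\dot H_N=-\Delta_Nu-(|A|^2+\Ric(\nu,\nu))u,\qquad(\theta-\alpha)^{\textstyle\cdot}=\partial_\eta u-qu,
\end{equation}
where
$$q=\frac{h_\partial(\bar\nu,\bar\nu)+\cos\theta\,A(\eta,\eta)-\partial_{\bar\nu}\theta}{\sin\theta}.$$
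The second formula is obtained by differentiating $\cos\alpha=-\langle\nu,n\rangle$ along the velocity $(u/\sin\theta)\bar\nu$; compare \cite{Li}. Since $N$ is minimal, taking the trace of $\nabla n$ gives
$$H=h_\partial(\bar\nu,\bar\nu)+\cos\theta\,A(\eta,\eta)+k\sin\theta .$$
Therefore $q+k=(H-\partial_{\bar\nu}\theta)/\sin\theta\geq0$.

The second variation of $\mathcal A_a$ is the nonnegative form
$$Q(u)=\int_N|\nabla u|^2-(|A|^2+\Ric(\nu,\nu))u^2-\int_{\partial N}qu^2 .$$
Let $u$ minimize $Q(u)+\eps\int_Nu^2-2(1-\eps)\int_{\partial N}u$. Replacing $u$ by $|u|$ shows that $u\geq0$. It solves the equation in \eqref{u}, with $\partial_\eta u-qu=1-\eps$ on $\partial N$. Every component has boundary, so $u>0$ by the strong maximum principle and the Hopf lemma. Since $q+k\geq0$, we have \eqref{u}.

Let $N^\tau$ be the image of $N$ under the flow with this $u$. Take $a'>a$ regular and close to $a$, so that $\theta_{a'}=\theta_a-(a'-a)$ near $\partial N$. By \eqref{var}, for $0<\tau\leq a'-a$ the hypersurface $N^\tau$ has negative mean curvature, and its contact angle is greater than $\theta_{a'}$.

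The hypersurface $N^0=N$ lies in the closure of $E_{a'}$ and is disjoint from $N_{a'}$. Indeed, the two contact angles exclude a boundary contact. An interior contact would make two components coincide, together with their boundaries.

Suppose that $N^\tau$ touches $N_{a'}$ for a first time $\tau\leq a'-a$. It touches from inside $E_{a'}$. At an interior point this forces $H_{N^\tau}\geq0$, and at a boundary point it forces $\alpha\leq\theta_{a'}$. Both are impossible. So $E_{a'}\setminus E_a$ contains the region swept out up to time $a'-a$, which gives \eqref{speed}.
\end{proof}

\subsection{A family of surfaces in each hypersurface}

\begin{lem}\label{secondfam}
The function $u$ of Lemma \ref{first} satisfies $\int_Nw^2u\geq64\pi(1-2\eps)\,x$.
\end{lem}

\begin{proof}
For a surface $S\subset N$ with unit normal $\mu$, put $\mathcal H=uH_S+\partial_\mu u$. By \eqref{u}, the leaves of a thin collar of $\partial N$, oriented towards $\partial N$, have $\mathcal H>1-2\eps$. For $|c|<1-2\eps$ we minimize
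$$\mathcal B_c(G)=\int_{\partial G\setminus\partial N}u-c\Vol(G)$$
among the sets $G\subset N$ which contain the half-width collar of $\partial_-N$ and miss that of $\partial_+N$. Apply the divergence theorem to $u$ times the gradient of the distance to $\partial N$, as in \eqref{barrier}. It shows that a minimizer $G_c$ contains the full collar of $\partial_-N$ and misses the full collar of $\partial_+N$.

Thus the frontier $S=S_c$ of $G_c$ is a smooth closed surface in the interior of $N$, with $\mathcal H=c$. It is homologous to $\partial_+N$, so $\chi_-(S)\geq x$ by Lemma \ref{smooth}. Comparing with unions and intersections shows that $G_c\subset G_{c'}$ for $c<c'$.

Under a variation of $S$ with normal speed $v$, the derivative of $\mathcal H$ is
$$\mathcal Lv=-\dv_S(u\nabla v)+\big(\Delta_Nu-\Delta_Su-(|A_S|^2+\Ric_N(\mu,\mu))u\big)v .$$
Here we used $\nabla^2u(\mu,\mu)=\Delta_Nu-\Delta_Su-H_S\partial_\mu u$. The operator $\mathcal L$ is nonnegative because $G_c$ minimizes. So there is a function $v>0$ with
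\begin{equation}\label{v}
\mathcal Lv+\eps uv=1 .
\end{equation}
Let $K_S$ be the Gauss curvature of $S$. The Gauss equations for $N\subset\Omega$ and $S\subset N$ give
$$|A|^2+\Ric(\nu,\nu)+|A_S|^2+\Ric_N(\mu,\mu)=\frac s2-K_S+\frac12\big(|A|^2+|A_S|^2+H_S^2\big).$$
Divide \eqref{v} by $uv$, substitute \eqref{u}, and integrate over a component $S_i$ of $S$. We obtain
$$\int_{S_i}\frac1{uv}\leq\int_{S_i}\Big(2\eps-\frac s2+K_S\Big)-\int_{S_i}\big(|\nabla\log u|^2+\langle\nabla\log u,\nabla\log v\rangle+|\nabla\log v|^2\big).$$
The last integrand is nonnegative. By Gauss--Bonnet and the inequality $w\leq2/z+w^2z/8$ for $z>0$,
$$-4\pi\chi(S_i)\leq\int_{S_i}\Big(w-\frac2{uv}\Big)\leq\frac18\int_{S_i}w^2uv .$$
The right-hand side is nonnegative, so we may sum over the components to get
\begin{equation}\label{fiber}
\int_Sw^2uv\geq32\pi\chi_-(S)\geq32\pi x .
\end{equation}

Let $S^\tau$ be the normal graph of $\tau v$ over $S$. By \eqref{v}, it has
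$$\mathcal H=c+\tau(1-\eps uv)+O(\tau^2).$$
If $c'>c$ is close to $c$, this is less than $c'$ for $0\leq\tau\leq c'-c$. Then $S^\tau$ cannot touch $S_{c'}$ from inside $G_{c'}$. So $G_{c'}\setminus G_c$ contains the region swept out up to time $c'-c$. By \eqref{fiber}, the nondecreasing function $c\mapsto\int_{G_c}w^2u$ has lower right derivative at least $32\pi x$ at every point. Integrating over $|c|<1-2\eps$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{GB}]
The function $a\mapsto\int_{E_a}w^2$ is nondecreasing on $I$. By Lemmas \ref{first} and \ref{secondfam}, its derivative is at least $64\pi(1-2\eps)x$ almost everywhere. Hence
$$\int_\Omega(s_-+4\eps)^2\,d\mu\geq64\pi(1-2\eps)\,x\,|I|=32\pi(1-2\eps)(\Lambda-2\pi)\,x .$$
Now let $\eps\to0$.
\end{proof}

\subsection{Bounds on the Yamabe invariant}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $x(f)>0$. The domain given by Proposition \ref{polygon} satisfies the hypotheses of Proposition \ref{GB} with $x=x(f)$. Therefore
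$$d\int_Ms_-^2\,d\mu+\eps\geq32\pi\big(2\pi d|\chi(B)|-\eps\big)x(f).$$
Dividing by $d\geq1$ and letting $\eps\to0$ gives \eqref{mainineq}. Apply this to a Yamabe minimizer of unit volume in any conformal class. Its constant scalar curvature is then at most $-8\pi\sqrt{|\chi(B)|\,x(f)}$.
\end{proof}

We recall what we need from Seiberg--Witten theory; see \cite[\S2.4]{GS}. Let $M$ be a closed oriented $4$-manifold with $b^+\geq2$ and a basic class $c$. Then $M$ has no metric of positive scalar curvature, and it contains no embedded sphere of nonnegative square whose homology class has infinite order. An embedded connected surface $S$ of square zero satisfies $|c\cdot S|\leq\chi_-(S)$. If $M$ is symplectic, its canonical class $K$ is basic \cite{T1}.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $S\subset\wt M$ represent $F$, with components $S_i$. The class $F$ has representatives outside any compact set. So $S_i\cdot S_i=S_i\cdot S=S_i\cdot F=0$.

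Since $\pi_1(B)$ is residually finite, $S$ embeds in a finite covering of $M$. Each component of this covering is symplectic, with $b^+\geq2$ and with canonical class pulled back from $M$. Summing the adjunction inequalities gives $\chi_-(S)\geq|K\cdot F|$. Thus
$$|\chi(B)|\,x(f)\geq|c_1(M)\cdot f^*c_1(B)| .$$
If this number is positive, Theorem \ref{main} gives the bound. If it is zero, the bound says that $Y(M)\leq0$, which holds as recalled above. For a Lefschetz fibration $K\cdot F=2g-2$, so the number is $4(g-1)(h-1)$.
\end{proof}

\section{An explicit family of symplectic examples}\label{examples}

Catanese and Rollenske \cite{CR} construct a Kodaira fibration with $c_1^2=\frac83c_2$. Let $g\geq2$ and $h_0\geq2$ be the genera of its fiber and base. Reversing the orientation of the fiber gives a surface bundle $E$ whose signature satisfies
$$3\tau(E)=-\tfrac23\chi(E)=-\tfrac83(g-1)(h_0-1).$$
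For $h\geq h_0$ put $d=\lfloor(h-1)/(h_0-1)\rfloor$. The surface $B$ of genus $h$ maps to the base of $E$ with degree $d$: collapse some handles, then use a covering. The pull-back $E_h\to B$ is a surface bundle of signature $d\tau(E)$.

Let $t_1,\dots,t_{2g+1}$ be the Dehn twists along a maximal chain of curves in the fiber. The relation
$$(t_1\cdots t_{2g}\,t_{2g+1}^2\,t_{2g}\cdots t_1)^2=1$$
defines a Lefschetz fibration $L\to S^2$ with total space $\mathbb{CP}^2\#(4g+5)\cpb$ \cite[Chapter 8]{GS}. We let $M_h\to B$ be the fiber sum of $E_h$ and $L$.

\begin{prop}\label{top}
The manifold $M_h$ is a minimal symplectic $4$-manifold of general type, with $\pi_1(M_h)\cong\pi_1(B)$ and $b^\pm\geq2$. Moreover,
\begin{equation}\label{c1}
c_1^2(M_h)=(g-1)\Big(8(h-1)-\tfrac83d(h_0-1)+4\Big).
\end{equation}
\end{prop}

\begin{proof}
A Lefschetz fibration of fiber genus at least two is symplectic \cite[\S10.2]{GS}. Ours is relatively minimal, and its base has positive genus, so it is minimal \cite{Sti}. The vanishing cycles normally generate the fundamental group of the fiber. Hence the projection is an isomorphism on $\pi_1$.

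For a fiber sum, $c_1^2(M_h)=c_1^2(E_h)+c_1^2(L)+8(g-1)$. Here $c_1^2(L)=4-4g$ and $c_1^2(E_h)=8(g-1)(h-1)+3d\tau(E)$, which gives \eqref{c1}. In particular $c_1^2>0$. Since also $\chi>0$ and $\tau<0$, we have
$$b^->b^+=\tfrac16(c_1^2+\chi)-1+2h\geq2h .$$
A minimal symplectic manifold with $c_1^2>0$ and $b^+\geq2$ is of general type.
\end{proof}

For any $a$ in the convex hull of the basic classes, LeBrun \cite{L3} proves that $\int s^2\,d\mu\geq32\pi^2a^2$. One can apply this to a finite cover, with either orientation, and divide by the degree. For our examples nothing is gained in this way.

\begin{prop}\label{undetected}
Let $M'$ be a connected covering of $M_h\#l\cpb$ of finite degree $m$. Then:
\begin{itemize}
\item[(1)] every $a$ in the convex hull of the basic classes of $M'$ has $a^2\leq m\,c_1^2(M_h)$;
\item[(2)] with the reversed orientation, $M'$ has no basic classes;
\item[(3)] the simplicial volume of $M'$ is zero.
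\end{itemize}
\end{prop}

\begin{proof}
The manifold $M'$ is a blow-up of the pull-back $X'$ of $M_h$ to a covering of $B$. As above, $X'$ is minimal, and its canonical class has $K^2=m\,c_1^2(M_h)$.

(1) By the blow-up formula it suffices to consider $X'$. If $c$ is a basic class, write $c=2C-K$. Taubes \cite{T2} shows that $C$ and $K-C$ are represented by possibly empty pseudoholomorphic curves. Since $X'$ is minimal, for a generic almost complex structure no irreducible curve has negative square. So any two of these classes have nonnegative intersection. For two basic classes we get
$$c\cdot c'=K^2-2\,C\cdot(K-C')-2\,C'\cdot(K-C)\leq K^2,$$
and (1) follows by bilinearity.

(2) The two consecutive twists $t_{2g+1}$ have the same vanishing cycle. Their thimbles form an embedded sphere of square $-2$, which lifts to $M'$. With the reversed orientation this sphere has positive square, and $b^+\geq2$.

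(3) The classifying space of $\pi_1(M')$ is a surface, so this follows from Gromov's mapping theorem \cite{Gr2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Blowing up does not change $K\cdot F=2g-2$. So Theorem \ref{main2} gives
$$Y(M_h\#l\cpb)\leq-4\pi\sqrt{2\cdot8(g-1)(h-1)}$$
for all $l\geq0$. By \eqref{c1}, the ratio $8(g-1)(h-1)/c_1^2(M_h)$ tends to $3/2$ as $h\to\infty$. The other assertions are Propositions \ref{top} and \ref{undetected}.
\end{proof}

\end{document}
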